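\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsfonts, amsmath}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}

\numberwithin{equation}{section}

\newenvironment{proofof}[1]{\medskip\noindent{\emph{Proof of #1.}}}{\hfill\qed\medskip}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\bw{{\mathbf w}}
\def\htop{h_{top}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Int}{Int}

\begin{document}

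\title{Entropy of homeomorphic H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B45, 37B40, 37E30, 37E05}
\keywords{entropy, H\'enon map, attractor, Ingram conjecture, inverse limit space}

\begin{abstract}
We prove an analogue of the Ingram Conjecture for the H\'enon family: on an open set of
parameters with small Jacobian, two H\'enon maps whose sets of bounded orbits are homeomorphic
have the same topological entropy. No hyperbolicity is assumed, and the homeomorphism need not
respect the dynamics or extend to the plane. We also show that every self-homeomorphism of such a
continuum has an additive index $R \in \Z$, which equals $1$ for the H\'enon map itself.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How much does an attractor, viewed only as a topological space, remember of the map that produced
it? Williams' description of expanding attractors as inverse limits \cite{W} made this question
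accessible, and the first non-hyperbolic test case was the family of tent maps $T_s$ with slope
$s \in [1,2]$. Ingram conjectured that different slopes give non-homeomorphic inverse limits
$\varprojlim([0,1],T_s)$. After partial results \cite{Kail, Stim, RS}, this was proved by Barge,
Bruin and \v{S}timac \cite{BBS}. As $\htop(T_s) = \log s$, their theorem says that the entropy of the
map is a topological invariant of the space. Bruin and \v{S}timac went on to show that, for
$s > \sqrt 2$, each self-homeomorphism of the inverse limit is isotopic to the $R$-th power of the
shift for some $R \in \Z$ \cite{BS1}, and has entropy $|R| \log s$ \cite{BS2}. In \cite{BS2} they asked
whether H\'enon attractors, of which these spaces are a simplified model, are rigid as well.

We write the H\'enon map as
\[
H_{a,b}(x,y) = (1 - ax^2 + by,\ x), \qquad b \neq 0,
\]
and put $q_a(x) = 1-ax^2$. Let $K_{a,b} \subset \R^2$ be the set of points whose full orbit is bounded,
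and let $\htop(H_{a,b})$ be the entropy of $H_{a,b}$ on this set. It attracts every bounded forward orbit,
and we call it the {\em global attractor}. For the parameters considered here it is a continuum,
consisting of a ray $\Gamma$ and a core onto which $\Gamma$ accumulates (Lemma~\ref{lem:ray}). The ray is an
unstable branch of a fixed point, and corresponds to the zero composant of $\varprojlim([0,1],T_s)$.

If $q_a$ has an attracting cycle and $b$ is small, the attractor is a unimodal inverse limit by
Barge and Holte \cite{BH}, and the one-dimensional theory applies. In general there is no such
reduction: see Barge \cite{Ba}, and Boro\'nski and \v{S}timac \cite{BoS1}, whose models for strange
attractors are inverse limits of densely branching trees. Homoclinic tangencies can also create very
complicated subcontinua \cite{BD}. For the parameters of Benedicks and Carleson \cite{BC} and Wang and
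Young \cite{WY}, the maps have been classified up to conjugacy \cite{BoS2}, but a classification up to
conjugacy does not separate the underlying spaces.

Let $\cA$ be the set of those $a \in (0,2)$ for which $\exp \htop(q_a)$ is a transcendental number larger
than $\sqrt 2$. Thus all but countably many slopes in $(\sqrt 2,2)$ are represented in $\cA$. Our main result is:

\begin{theorem}\label{thm:main}
There is an open set $\cU \subset \R^2$ containing $\cA \times \{0\}$ with the following property. If
$(a,b), (a',b') \in \cU$, $bb' \neq 0$, and $K_{a,b}$ is homeomorphic to $K_{a',b'}$, then
$\htop(H_{a,b}) = \htop(H_{a',b'})$.
\end{theorem}

No parameter with $b \neq 0$ is removed from $\cU$. The maps may have homoclinic tangencies or infinitely many sinks,
and $b$, $b'$ may have either sign. Since $\cA$ contains Misiurewicz parameters, $\cU$ contains a set of
positive measure of parameters with strange attractors \cite{WY}. Nothing is assumed about the
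homeomorphism. One consequence is:

\begin{cor}\label{cor:many}
There is a rectangle $[a_1,a_2] \times [-b_0,b_0] \subset \cU$ such that for every $b$ with
$0 < |b| \le b_0$, the continua $K_{a,b}$, $a \in [a_1,a_2]$, fall into continuum many homeomorphism classes.
\end{cor}

The proof also produces the counterpart of the integer $R$ above.

\begin{theorem}\label{thm:index}
Let $(a,b) \in \cU$, $b \ne 0$. There are a homomorphism $R$ from the group of homeomorphisms of $K_{a,b}$ to
$\Z$ with $R(H_{a,b}) = 1$, and an orbit $(z_n)$ in $\Gamma$, such that for every homeomorphism $h$ and all
large $n$ the point $h(z_n)$ lies on $\Gamma$ between $z_{n+R(h)-1}$ and $z_{n+R(h)+1}$. In particular,
$H_{a,b}|_{K_{a,b}}$ is not a $k$-th power of a homeomorphism for any $k \ge 2$, and is not conjugate to its inverse.
\end{theorem}

From \cite{BBS} we take the idea of recognizing the {\em salient} points $z_n$ as centers of long symmetric
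arcs of the ray. For $b \neq 0$ this symmetry is in general lost: neighboring strands fold at slightly different places, and
after iteration the two sides of $z_n$ can differ in exponentially many subarcs, some of which make up a definite
proportion of the whole. We therefore allow symmetries with gaps, and charge each gap a small power of its
size. In Section~\ref{sec:matchings} we use the dissipation to construct such symmetries at low cost, with tools going back to
Yomdin \cite{Y} and to \cite{BC}. In Section~\ref{sec:variation} we show that relative sizes of arcs hardly
depend on the metric used to measure them, with bounds that are uniform over all metrics. This is what allows
us to choose $\cU$ before the homeomorphism is given. In Section~\ref{sec:symmetric} we prove that cheap
symmetries exist only near the salient points, because any other mismatch keeps splitting in two under
iteration. A homeomorphism must then shift the indices of the salient points, and their spacing gives the entropy.

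Some questions are not settled here. We do not prove that $\htop(h) = |R(h)|\, \htop(H_{a,b})$, which would answer
the question of \cite{BS2} on $\cU$ in its original form. As in \cite{BBS}, the ray is essential and we say nothing about
homeomorphisms between the cores alone. Finally, our compactness arguments give no explicit size for $\cU$.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:proofs} we fix $a_* \in \cA$ and write $q = q_{a_*}$ and $s = \exp \htop(q) \in (\sqrt 2, 2)$.
We say that $f = H_{a,b}$ is {\em close to $q$} if $b \ne 0$ and $(a,b)$ lies in a sufficiently small
neighborhood of $(a_*,0)$, and $f_i \to q$ means that $(a_i,b_i) \to (a_*,0)$ with $b_i \neq 0$. We write $K = K_{a,b}$.
Euclidean norm and length are denoted by $|\cdot|$ and $\len$.

We write the tent map as $T(x) = 1 - s|x|$ on $[-\omega,\omega]$, where $\omega = 1/(s-1)$.
For $k \ge 1$, the point $c_k = T^k(0)$ is the value at $s$ of an integer polynomial of degree $k-1$. Since $s$ is
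transcendental, the orbit of $0$ is infinite and
\begin{equation}\label{eq:ck}
c_k \neq -c_l \quad \text{for all } k,l \ge 1.
\end{equation}
Hence $q$ is not renormalizable and has only repelling cycles, and the Milnor--Thurston semi-conjugacy is a
conjugacy \cite{MT, MS}. That is, if $u < -1$ is the negative fixed point of $q$, there is an odd increasing
homeomorphism $\pi : [u,-u] \to [-\omega,\omega]$ with $\pi \circ q = T \circ \pi$.

Fix $\xi \in (1,|u|)$. Then $q$ maps $[-\xi,\xi]$ into its interior. Put
\[
D = [-\xi,\xi]^2 \subset Q = [-2,2]^2, \qquad A = \bigcap_{n \ge 0} f^n(D).
\]
For $f$ close to $q$ we have $f(D) \subset D$ and $f^2(D) \subset \Int D$.

Since $s > \sqrt 2$, the map $T$ is mixing on its core, and its transfer operator on the functions of bounded variation on
$\pi([-\xi,\xi])$ has a spectral gap \cite{HK}. So there are $\vartheta < 1$ and a function $\varrho$ of bounded variation
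such that for every interval $J \subset \pi([-\xi,\xi])$,
\begin{equation}\label{eq:gap}
\#\{x \in J : T^j(x) = y\} = s^j |J| \varrho(y) + O((\vartheta s)^j),
\end{equation}
uniformly in $y$ outside a countable set. We fix
\[
\lambda \in (\max\{1,\vartheta s\},\, s), \qquad L = 12, \qquad \beta = \log \lambda/\log L.
\]
Note that $\|Df\| \le L$ on $Q$.

The map $f$ has a saddle $(u_f,u_f)$ near $(u,u)$, with unstable eigenvalue $\mu_f$ near $\mu = q'(u) > 1$. Its
unstable manifold has an analytic parametrization $\gamma = \gamma_f : \R \to \R^2$ with
$\gamma(\mu_f t) = f(\gamma(t))$, normalized so that the first coordinate has derivative $1$ at $t=0$. As $f \to q$, it
converges with all derivatives, uniformly on compact sets, to $t \mapsto (X(t), X(t/\mu))$, where $X$ is analytic and
$X(\mu t) = q(X(t))$. The {\em ray} is $\Gamma = \gamma([0,\infty))$, ordered by its parameter. For large $t$,
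$X(t)$ lies in the core $[1-a_*,1]$, so we can fix $t_1 > 0$ with $\gamma([t_1,\infty)) \subset D$ for all $f$ close to $q$.

For $t \ge 0$ let $\chi(t)$ be the total variation of $\pi \circ X$ on $[0,t]$. Then $\chi$ is a homeomorphism of
$[0,\infty)$, $\chi(\mu t) = s\chi(t)$, and $\pi \circ X = g \circ \chi$, where $g$ is determined by
\[
g(t) = t - \omega \ \text{ for } 0 \le t \le s\omega, \qquad g(st) = T(g(t)).
\]
Let $t_0 = \chi^{-1}(\omega)$, the first positive zero of $X$. The {\em salient points} of $f$ are
$z_n = f^n(\gamma(t_0))$.

The area argument in the next proof is familiar from the study of the basin of the H\'enon attractor, see \cite{BV}.

\begin{lem}\label{lem:ray}
If $f$ is close to $q$, then $K = \Gamma \cup A = \Cl \Gamma \subset Q$, and $\gamma:[0,\infty) \to \Gamma$ is a
homeomorphism. Moreover, $\Gamma$ is the set of points of $K$ having an open neighborhood in $K$ homeomorphic to an interval.
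\end{lem}

\begin{proof}
Write orbits as $(x_n,x_{n-1})$, where $x_{n+1} = 1 - ax_n^2 + bx_{n-1}$. For a bounded orbit, $m = \sup|x_n|$ satisfies
$am^2 \le 1 + (1+|b|)m$, so $K \subset Q$. The numbers $\delta_n = x_n - u_f$ satisfy
$\delta_{n+1} = -a(x_n+u_f)\delta_n + b\delta_{n-1}$, and $-a(x_n+u_f) > 3/2$ if $x_n \le 0$. So if $x_n \le 0$ for all
$n \le k$, then $\sup_{n \le k} |\delta_n| \le \frac34 \sup_{n \le k+1}|\delta_n|$. This proves:
\begin{itemize}
\item[($*$)] a bounded orbit with $x_n \le 0$ for all sufficiently negative $n$ converges to $(u_f,u_f)$ as $n \to -\infty$.
\end{itemize}
On $K$ we have $x_n < \xi$, and $|x_n| \le \xi$ implies $|x_{n+1}| \le \xi$. So an orbit in $K \setminus A$ has
$x_n < -\xi$ for all sufficiently negative $n$, and lies in $\gamma(\R)$ by ($*$). A fundamental domain of the
branch $\gamma((-\infty,0))$ lies outside $Q$. Hence $K \setminus A = \Gamma$. As
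$\gamma([\mu_f^n t_1,\infty)) \subset f^n(D)$, the ray accumulates only on $A$, and $\gamma$ is a homeomorphism onto the
open subset $\Gamma$ of $K$.

We show that $A \subset \Cl \Gamma$. Let $p$ be the positive fixed point of $q$. Since $s > \sqrt2$, we have
$1-a_* < -p$. Put $Y_0(x) = \sgn(b)\sqrt{(1-x)/a_*}$. If $b<0$, let $J = [-2,x_r]$ with $p<x_r<1$. If $b>0$, let
$J = [x_l,x_r]$ with $1-a_* < x_l < -p$ and $Y_0(x_l) < x_r < 1$. In both cases $\Int J$ contains $Y_0(J)$ and $[-p,p]$.
The unstable manifold of the saddle near $(u,u)$ if $b<0$, or near $(p,p)$ if $b>0$, contains the graph of a function
$Y : J \to J$ which is $C^1$-close to $Y_0$ and satisfies $x = 1 - aY(x)^2 + bY(Y(x))$. We claim that
\begin{equation}\label{eq:outer}
by \le bY(x) \quad \text{for all } (x,y) \in K \text{ with } x \in J.
\end{equation}
Otherwise $\sgn(b)(y - Y(x))$ has a maximum $m>0$ on this set, at a point $(x,y)$ with preimage $(y,y')$. Then $y$ and
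$Y(x)$ have the same sign, and $ay^2 = 1-x+by'$ shows that $y = Y(x) + O(b) \in J$. Therefore
\begin{align*}
am(|y| + |Y(x)|) &= a(y^2 - Y(x)^2)\\
&= b\,(y' - Y(y)) + b\,(Y(y) - Y(Y(x))) \le |b|\,m\,(1+\sup|Y'|),
\end{align*}
which is impossible for small $b$. This proves \eqref{eq:outer}.

Choose an iterated preimage $x_S \in (0,p)$ of $p$ so close to $p$ that $y_S = |Y_0(x_S)|$ satisfies $[-y_S,y_S] \subset \Int J$.
Note that $y_S > p$. The orbit of $x_S$ avoids $0$, so the stable manifold of the saddle near $(p,p)$ contains an arc
$S = \{(\ell(y),y) : |y| \le 2\}$ with $\ell$ $C^1$-close to the constant $x_S$. The ray crosses $S$ transversally. By the
inclination lemma, $\Cl \Gamma$ contains this saddle and its unstable manifold. So for both signs of $b$ the region
\[
\Omega = \{(x,y) : y \in J,\ \ell(y) \le x \le 1 - ay^2 + bY(y)\}
\]
has its boundary in $S \cup \Cl\Gamma$. A point $(x,y) \in K$ with $x \ge \ell(y)$ has $|y| \le y_S + o(1)$, and lies in
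$\Omega$ by \eqref{eq:outer} applied to its preimage. Suppose that the backward orbit of $z \in A$ visits $\Omega$ only finitely
often. Then for all sufficiently negative $n$ we have $x_n \le x_S + o(1)$, so $|x_{n-1}| > p$, so $x_{n-1} < 0$. This contradicts
($*$), as $(u_f,u_f) \notin D$. Thus $z \in f^n(\Omega)$ for infinitely many $n \ge 0$. The area of $f^n(\Omega)$ tends to $0$ and
$f^n(S)$ shrinks to a point of $\Cl\Gamma$. Hence $z \in \Cl \Gamma$.

Finally, suppose that $z \in A$ has an open neighborhood $O$ in $K$ homeomorphic to an interval. Let $I$ be a component of
$\{t \ge 0 : \gamma(t) \in O\}$. Then $\gamma(I)$ is a proper open subinterval of $O$, so it has a boundary point in $O$. This point
cannot correspond to a finite endpoint of $I$, so $\gamma(t)$ converges as $t \to \infty$. Then $A$ is a single point, which is false
since $A$ contains an orbit of period two.
\end{proof}

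We shall measure curves in a way that can be transported by any homeomorphism.

\begin{df}\label{df:gauge}
A {\em gauge} is a metric $d$ on $Q$ which induces the usual topology and satisfies $d(z,z') \ge C_0|z-z'|$. The constant
$C_0 \ge 1$ will be fixed in Lemma~\ref{lem:length}. The {\em variation} of a curve $\sigma$ in $Q$ is
\[
V(\sigma) = \sup \sum_j \max\{ d(\sigma(t_{j-1}),\sigma(t_j)) - 1,\ 0\},
\]
the supremum being over all finite increasing sequences of parameters. We put $V^+ = V+1$. For $z \in \Gamma$, $v(z)$ denotes the variation of
the arc of $\Gamma$ from its endpoint to $z$.
\end{df}

This is the truncated variation, known from probability theory. If $\sigma$ is the concatenation of $\sigma_1$ and $\sigma_2$, then
\[
V(\sigma_1) + V(\sigma_2) \le V(\sigma) \le V(\sigma_1) + V(\sigma_2) + 1,
\]
so $V$ is superadditive and $V^+$ is subadditive. Choose $c_d > 0$ such that $|z-z'| \le c_d$ implies $d(z,z') \le 1$. A sum
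as in Definition~\ref{df:gauge} has at most $\len(\sigma)/c_d$ non-zero terms. In particular, $V(\sigma)$ is at most a constant,
depending on $d$, times $\len(\sigma)$.

\begin{df}\label{df:matching}
A {\em matching} of two curves $\sigma : I \to Q$ and $\tau : I' \to Q$ consists of an increasing bijection $\theta : E \to E'$
between subsets of $I$ and $I'$, and finitely many closed subcurves of $\sigma$ and $\tau$, the {\em gaps}, whose parameter intervals
cover $I \setminus E$ and $I' \setminus E'$. Its {\em error} is $\sup_{t \in E} d(\sigma(t),\tau(\theta t))$. For
$\alpha \in (0,1]$, its {\em $\alpha$-cost} is $\cost_\alpha = \sum_G V^+(G)^\alpha$, summed over the gaps.
\end{df}

Each gap costs at least $1$, and $\cost_1 \le \cost_\alpha^{1/\alpha}$. If we cut $\sigma$ and $\tau$ at matched points, the matching
restricts to the resulting subcurves, without increase of error or cost.

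\begin{lem}\label{lem:compare}
If $\sigma$ and $\tau$ have a matching with error $\delta$, then
\[
V(\sigma) \le V(\tau) + 2 \cost_1 + 2\delta \len(\sigma)/c_d .
\]
\end{lem}

\begin{proof}
If $\sigma$ has $m$ gaps, their complement consists of at most $m+1$ subcurves $P_l$, all of whose points are matched. Subadditivity of $V^+$
and $m \le \cost_1$ give $V(\sigma) \le 2\cost_1 + \sum_l V(P_l)$. Take sums as in Definition~\ref{df:gauge} for the $P_l$. Together they have at
most $\len(\sigma)/c_d$ non-zero terms. Under $\theta$ each term changes by at most $2\delta$, and the corresponding parameter intervals of
$\tau$ do not overlap.
\end{proof}

\section{Construction of matchings}\label{sec:matchings}

In this section and the next, $r \ge 1 + 8/\beta$ is a fixed integer. The letter $C$ denotes constants which may depend on $a_*$, on $r$, and on the
fixed data of the statement being proved, {\em but never on $f$, on the gauge, or on the time $n$}. In the same way, how close $f$ has to be
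to $q$ never depends on the gauge or on $n$.

For a $C^r$ curve or function $\sigma$, affinely reparametrized by $[0,1]$, let
\[
\|\sigma\| = \sum_{k=1}^r \frac{\sup|\sigma^{(k)}|}{k!}.
\]
Restriction to a subinterval of relative length $\rho$ multiplies $\|\sigma\|$ by at most $\rho$. The Leibniz rule gives
$\|x^2\| \le 2\sup|x|\,\|x\| + \|x\|^2$, and so
\begin{equation}\label{eq:norm}
\|f\sigma\| \le L\|\sigma\| \quad \text{for curves in $D$ with } \|\sigma\| \le 1.
\end{equation}
We also use the Landau--Kolmogorov inequality $\|\sigma\| \le C(\diam \sigma + \sup|\sigma^{(r)}|)$.

Let $\cS$ be the set of curves in $D$ with $\|\sigma\| \le 1$. Given $f$ and a gauge, put
\[
M_n = \sup_{\sigma \in \cS} V^+(f^n\sigma), \qquad B_n = \max_{0 \le j \le n} \lambda^{n-j} M_j .
\]
Cutting a curve into $L$ equal parts shows that $M_{n+1} \le LM_n$. Hence
\[
\lambda B_n \le B_{n+1} \le LB_n .
\]
If $\sigma$ is a curve in $D$ with $\|\sigma\| \le \rho \le 1$, and $0 \le j \le n$, then
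\begin{equation}\label{eq:small}
V^+(f^{n-j}\sigma) \le \max\{\lambda\rho^\beta, \lambda^{-n}\}\, B_n .
\end{equation}
Indeed, by \eqref{eq:norm} the curve stays in $\cS$ for $k = \lfloor \log_L(1/\rho) \rfloor$ iterates. So the left side is at most
$M_{n-j-k} \le \lambda^{-k}B_n$ if $j+k \le n$, and at most $M_0 \le \lambda^{-n}B_n$ otherwise.

The next two lemmas are elementary forms of Yomdin's reparametrization method \cite{Y}.

\begin{lem}\label{lem:slow}
Let $\sigma$ be a curve or function on $[0,1]$ with $\|\sigma\| \le 1$, and let $0<\rho \le 1$. Then $\{t : |\sigma'(t)| \le \rho\}$ is
covered by at most $C\rho^{-1/(r-1)}$ closed intervals $G$ with $\|\sigma|_G\| \le C\rho$.
\end{lem}

\begin{proof}
Cut $[0,1]$ into $\lceil \rho^{-1/(r-1)} \rceil$ equal intervals. On each of them $\sigma'$ is within $r\rho$ of its Taylor polynomial $P$ of degree
$r-2$. The set where $|P| \le (r+1)\rho$ has at most $r$ components. On each component $|\sigma'| \le (2r+1)\rho$, and after affine
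reparametrization the $r$-th derivative is at most $r!\rho$. Apply the Landau--Kolmogorov inequality.
\end{proof}

\begin{lem}\label{lem:length}
If $C_0$ is large enough, depending on $a_*$ and $r$, and $f$ is close to $q$, then for every gauge:
\begin{itemize}
\item[(i)] $\len(f^n\sigma) \le CB_n$ for all $\sigma \in \cS$ and $n \ge 0$;
\item[(ii)] $M_n = B_n$ for infinitely many $n$.
\end{itemize}
\end{lem}

\begin{proof}
(i) A curve of $\cS$ with diameter at most $\rho \le 1$ can be cut into $\lceil \rho^{-1/r} \rceil$ equal parts with $\|\cdot\| \le C_1\rho$, where
$C_1 \ge 1$ depends only on $r$. Take $\rho = L^{-k}/C_1$. Since $L^{1/r} < \lambda$, we can fix $k$ so large that the number of parts is at most
$\lambda^k/2$. Their $f^k$-images belong to $\cS$. An arbitrary curve of $\cS$ can be cut into $L^k$ parts whose $f^k$-images belong to $\cS$.

Using these two rules inductively, we cut $f^{mk}\sigma$ into $P_m$ curves of $\cS$. If $C_0 \ge 2/\rho$, each curve with diameter larger than $\rho$ has
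$V \ge 1$, so there are at most $B_{mk}$ of these. Thus $P_{m+1} \le \frac12 \lambda^k P_m + L^k B_{mk}$, and $P_m \le 2L^kB_{mk}$ by induction.
Curves in $\cS$ have length at most $1$, so (i) follows.

(ii) By Misiurewicz's theorem \cite{Mi} there are $k$ and an interval $J \subset [-\xi,\xi]$ containing $l+2$ non-overlapping intervals whose
$q^k$-images cover $J$, with $l > \lambda^k$. Let $J_0 \subset \Int J$ be the convex hull of the $l$ inner ones. If $f$ is close to $q$, the $f^k$-image of any
curve in $D$ crossing the strip $J_0 \times [-\xi,\xi]$ crosses it at least $l$ times. For $C_0 \ge 2/|J_0|$ each crossing contributes at least $1$ to $V$.
So $\lambda^{-n}M_n$ is unbounded, and infinitely often reaches a new maximum.
\end{proof}

We now construct almost vertical curves which are strongly contracted. This is a version of the construction of stable leaves of finite order in
\cite{BC}; we include the short proof. Put $\kappa = |b|^{1/20}$. For $z \in D$, let $\bv_j$ and $\bw_j$ be the images of $(1,0)$ and $(0,1)$ under $Df^j(z)$, and set
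\[
p_j = -\langle \bv_j,\bw_j \rangle/|\bv_j|^2, \qquad \bu_j = \bw_j + p_j\bv_j .
\]
Then $\bu_j \perp \bv_j$ and $|\bu_j| = |b|^j/|\bv_j|$. Fix $m \ge 1$. We call $z$ {\em $c$-expanding} if $|\bv_j| \ge c\kappa^j$ for $0 \le j \le m$. A {\em leaf}
is a maximal solution curve in $D$ of the smooth equation $dx/dy = p_m(x,y)$.

\begin{lem}\label{lem:leaf}
Let $f$ be close to $q$, and let $z \in D$ be $1$-expanding and at distance at least $\kappa$ from the vertical sides of $D$. Then the leaf through $z$ joins the top
of $D$ to its bottom, satisfies $|dx/dy| \le \kappa^{16}$, and its $f^m$-image has length at most $\kappa^{m}$.
\end{lem}

\begin{proof}
From $Df\,\bu_j = \bu_{j+1} + (p_j - p_{j+1})\bv_{j+1}$ we get $|p_{j+1} - p_j| \le |Df\,\bu_j|/|\bv_{j+1}|$. Here $p_0 = 0$, $Df\,\bu_0 = (b,0)$ and
$|\bv_1| \ge 1$. So at a $\frac14$-expanding point
\begin{equation}\label{eq:slopes}
|p_1| \le \kappa^{20}, \qquad |\bu_j| \le 4\kappa^{19j} \ \ (j \le m), \qquad |p_{j+1}-p_j| \le 16L\kappa^{17j} \ \ (1 \le j<m).
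\end{equation}
For small $\kappa$ and $1 \le j \le m$ this gives $|p_j| \le \kappa^{16}/4$ and
\[
|Df^j(p_m,1)| = |\bu_j + (p_m-p_j)\bv_j| \le \kappa^{16j}/4 .
\]
By continuity it remains to prove the following: if $z'$ is joined to $z$ by a piece of leaf consisting of $\frac14$-expanding points, then $z'$ is
$\frac12$-expanding.

Let $F_j = Df(f^jz)$ and $F_j' = Df(f^jz')$, and let $\bv_j$, $\bv'_j$ refer to $z$, $z'$. The first coordinates of $f^jz$ and $f^jz'$ differ by at most
$\kappa^{16\max\{j,1\}}$, so $\|F_j - F_j'\| \le 4\kappa^{8(j+1)}$. For $W_j = |\det(\bv_j,\bv_j')|$ we have $W_0 = 0$ and
\[
W_{j+1} \le |b|W_j + 4L^{2j+1}\kappa^{8(j+1)},
\]
whence $W_j \le L^{2j}\kappa^{8j}$. The sine of the angle between $\bv_j$ and $\bv_j'$ is thus at most $4L^{2j}\kappa^{6j}$, and is zero for $j = 0$. So the
corresponding unit vectors differ, up to sign, by at most $8L^{2j}\kappa^{3(j+1)}$. For $0 \le j<m$ it follows that
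\[
\left| \frac{|\bv'_{j+1}|}{|\bv'_j|} - \frac{|\bv_{j+1}|}{|\bv_j|} \right| \le 9L^{2j+1}\kappa^{3(j+1)} \le \kappa^{j+1}\frac{|\bv_{j+1}|}{|\bv_j|},
\]
where we used $|\bv_{j+1}|/|\bv_j| \ge \kappa^{j+1}L^{-j}$ and $\kappa \le L^{-3}$. Hence
$|\bv_j'| \ge |\bv_j| \prod_{i \ge 1}(1-\kappa^i) \ge \kappa^j/2$ for $j \le m$.
\end{proof}

A {\em $\Lambda$-graph over $J$} is a curve $x \mapsto (x,Y(x))$, $x \in J$, contained in $D$, with $|Y^{(k)}| \le \Lambda$ for $1 \le k \le r$.

\begin{pro}\label{pro:matching}
Let $\Lambda \ge 1$ and $\alpha \in (0,1]$, and suppose that $r \ge 1 + 8/(\alpha\beta)$. Given $\eps>0$, the following holds for $f$ close to $q$, every gauge and all
$n \ge 1/(2|b|)$. If $\sigma$ and $\tau$ are $\Lambda$-graphs over the same interval $J$, then $f^n\sigma$ and $f^n\tau$ have a matching with
$\cost_\alpha \le \eps B_n^\alpha$ in which matched points are at Euclidean distance at most $L^{-n}$.
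\end{pro}

\begin{proof}
Let $m$ be minimal with $\kappa^m \le L^{-2n}$; then $m \le n$. Consider all leaves through those $1$-expanding points of $\sigma$ or $\tau$ whose first coordinate
is at distance at least $\kappa$ from $\partial J$. By Lemma~\ref{lem:leaf}, each of them meets both graphs exactly once. Distinct leaves are disjoint, so they
define an increasing bijection $\theta$ between subsets of $J$. After $n$ iterates, matched points are at distance at most $L^{n-m}\kappa^m \le L^{-n}$.

It remains to cover the unmatched points by gaps. We do this for $\sigma$; the same works for $\tau$. The two end pieces of width $\kappa$ have
$V^+ \le C\max\{\kappa^\beta,\lambda^{-n}\}B_n$ by \eqref{eq:small}. At any other unmatched point there is a first $j \le m$ with $|\bv_j| < \kappa^j$, and
$j \ge 2$. The estimates \eqref{eq:slopes} hold up to time $j-1$. So $\bw_j = Df\,\bu_{j-1} - p_{j-1}\bv_j$ has norm at most $2\kappa^j$, and
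\[
|(f^j\sigma)'| \le (1+2\Lambda)\kappa^j
\]
at this point. Cut $\sigma$ into at most $CL^j$ pieces whose $f^j$-images are in $\cS$, and apply Lemma~\ref{lem:slow} to each image. We find that the points
with a given $j$ are covered by at most $CL^j\kappa^{-j/(r-1)}$ intervals $G$ with $\|f^j\sigma|_G\| \le C\kappa^j$. These will be our gaps. By the minimality of $m$,
\[
\lambda^{-n} = (L^{-2n})^{\beta/2} \le \kappa^{\beta(j-1)/2} \le \kappa^{\beta j/4},
\]
so \eqref{eq:small} gives $V^+(f^n\sigma|_G) \le C\kappa^{\beta j/4}B_n$. Since $1/(r-1) \le \alpha\beta/8$, we obtain
\[
\cost_\alpha \le C\Big( \kappa^{\alpha\beta} + \lambda^{-\alpha n} + \sum_{j \ge 2} \big(L\kappa^{\alpha\beta/8}\big)^j \Big) B_n^\alpha .
\]
The factor in brackets tends to $0$ with $b$.
\end{proof}

\section{Distribution of the variation}\label{sec:variation}

We call $n$ {\em large for $(f,d)$} if $n \ge 1/|b|$, if $|z-z'| \le L^{-n/2}$ implies $d(z,z') \le |b|c_d$, and if $v(\gamma(t_1)) \le |b|\lambda^n$.
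All but finitely many $n$ are large for a given pair $(f,d)$. When we consider a sequence $(f_i,d_i)$, the quantities $V$, $v$, $M_n$, $B_n$ in the
$i$-th term of a formula refer to $(f_i,d_i)$, and $\gamma_i = \gamma_{f_i}$, $\mu_i = \mu_{f_i}$.

\begin{lem}\label{lem:conformal}
Let $f_i \to q$, let $d_i$ be arbitrary gauges, and let $n_i$ be large for $(f_i,d_i)$. After passing to a subsequence, there is $w \ge 0$ such that
\begin{equation}\label{eq:equi}
V(f_i^{n_i-k}\sigma_i)/B_{n_i} \to w\, s^{-k}\, |\pi(J)|
\end{equation}
for every $k \in \Z$, every $\Lambda$, and every sequence of $\Lambda$-graphs $\sigma_i$ over intervals $J_i \to J$.
\end{lem}

\begin{proof}
For each $k$, consider the non-decreasing functions
\[
x \mapsto V\big(f_i^{n_i-k}([-\xi,x] \times \{0\})\big)/B_{n_i}
\]
on $[-\xi,\xi]$. The variation is additive up to an error $1$, and $B_{n_i} \to \infty$. By \eqref{eq:small} and a diagonal argument, we can assume that for every
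$k$ these functions converge uniformly to the distribution function of a non-atomic measure $\nu_k$. For $k \ge 0$ its total mass is at most $C\lambda^{-k}$.

Proposition~\ref{pro:matching} with $\alpha = 1$ matches the images under $f_i^{n_i-k}$ of $\sigma_i$ and $J_i \times \{0\}$ with $\cost_1 = o(B_{n_i})$ and,
for large $i$, with error at most $|b_i|c_{d_i}$. Both images have length $O(B_{n_i})$ by Lemma~\ref{lem:length}. So by Lemma~\ref{lem:compare} the left side of
\eqref{eq:equi} converges to $\nu_k(J)$.

If the closed interval $J$ does not contain $0$, then the curves $f_i(J \times \{0\})$ are $\Lambda$-graphs, for some $\Lambda$, over intervals converging to $q(J)$. Hence
$\nu_k(J) = \nu_{k+1}(q(J))$. Iterating this and using \eqref{eq:gap}, we get for every interval $J$, as $j \to \infty$,
\begin{align*}
\nu_k(J) &= \int \#\{x \in J : q^j(x) = y\}\, d\nu_{k+j}(y) \\
&= |\pi(J)|\, s^j \int \varrho \circ \pi \, d\nu_{k+j} + O\big((\vartheta s/\lambda)^j\big).
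\end{align*}
As $\vartheta s < \lambda$, it follows that $\nu_k(J) = w_k|\pi(J)|$ with $w_k$ independent of $J$. The relation $\nu_k(J) = \nu_{k+1}(q(J))$ gives $w_k = sw_{k+1}$.
\end{proof}

\begin{lem}\label{lem:records}
If $M_{n_i} = B_{n_i}$ for all $i$ in Lemma~\ref{lem:conformal}, then $w > 0$. If $f$ is close to $q$, then for every gauge $M_n = B_n$ for all but finitely many $n$.
\end{lem}

\begin{proof}
Choose $\sigma_i \in \cS$ with $V(f_i^{n_i}\sigma_i)/B_{n_i} \to 1$, and a small $\rho>0$. Lemma~\ref{lem:slow}, applied to the first coordinate of $\sigma_i$, gives at most
$C\rho^{-1/(r-1)}$ intervals $G$ with $\|f_i\sigma_i|_G\| \le C(\rho + |b_i|)$. By \eqref{eq:small} they contribute at most $C\rho^{\beta - 1/(r-1)} + o(1)$ to
$V(f_i^{n_i}\sigma_i)/B_{n_i}$. Fix $\rho$ so that $C\rho^{\beta-1/(r-1)} < 1 - \lambda/s$. The rest of $\sigma_i$ consists of a bounded number of $\Lambda$-graphs,
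with $\Lambda$ depending on $\rho$. Along a subsequence they lie over intervals converging to $J^1, \dots, J^l$, and \eqref{eq:equi} with $k = 0$ gives
$w\sum_j |\pi(J^j)| > \lambda/s$. So $w>0$. With $k=-1$ it gives, along this subsequence,
\[
\liminf_i\, M_{n_i+1}/B_{n_i} \ge s\,w\sum_j|\pi(J^j)| > \lambda,
\]
and so $M_{n_i+1} = B_{n_i+1}$ for infinitely many $i$.

Since the sequence was arbitrary, the following holds for $f$ close to $q$ and every gauge: if $n$ is large for $(f,d)$ and $M_n = B_n$, then $M_{n+1} = B_{n+1}$. Now use
Lemma~\ref{lem:length}(ii).
\end{proof}

Choose $n_*(f,d)$ so that every $n \ge n_*(f,d)$ is large for $(f,d)$ and satisfies $M_n = B_n$. A {\em test sequence} is a sequence $(f_i,d_i,n_i)$ with $f_i \to q$ and
$n_i \ge n_*(f_i,d_i)$. We always pass to a subsequence for which \eqref{eq:equi} holds, necessarily with $w>0$.

\begin{pro}\label{pro:ray}
Along a test sequence,
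\[
v(f_i^{n_i}\gamma_i(t))/B_{n_i} \to w\chi(t)
\]
locally uniformly in $t \ge 0$, and $\len(f_i^{n_i}\gamma_i[0,t]) = O(B_{n_i})$ for each $t$.
\end{pro}

\begin{proof}
The arc $f^n\gamma[0,t_1]$ is the union of $\gamma[0,t_1]$ and the arcs $f^j\gamma[t_1,\mu_ft_1]$, $0 \le j<n$. For bounded $t > t_1$, the arc $\gamma[t_1,t]$ consists of boundedly
many curves of $\cS$. With Lemma~\ref{lem:length} this gives the bound on the length.

Fix $t>0$ and a large $k$, and cut $f_i^{n_i}\gamma_i[0,t] = f_i^{n_i-k}\gamma_i[0,\mu_i^kt]$ at the parameter $t_1$. By the same decomposition, the first part has variation
at most $(C\lambda^{-k} + o(1))B_{n_i}$. The curves $\gamma_i[t_1,\mu_i^kt]$ converge in $C^r$. Outside small neighborhoods of the finitely many critical points of $X$ they are
$\Lambda$-graphs, and by \eqref{eq:small} these neighborhoods contribute arbitrarily little. So by \eqref{eq:equi} the variation of the second part, divided by $B_{n_i}$, tends to
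\[
ws^{-k}\big(\chi(\mu^kt) - \chi(t_1)\big) = w\chi(t) - ws^{-k}\chi(t_1).
\]
Let $k \to \infty$. The convergence is locally uniform because the functions are monotone and $\chi$ is continuous.
\end{proof}

In particular, if $f$ is close to $q$, then for every gauge
\begin{equation}\label{eq:Bv}
B_n \le C v(z_n) \quad \text{for all } n \ge n_*(f,d).
\end{equation}

\begin{lem}\label{lem:entropy}
If $f$ is close to $q$, then $\htop(f) = \limsup_n \frac1n \log v(z_n)$ for every gauge.
\end{lem}

\begin{proof}
The number $v(z_n)$ is at most a constant, depending on $d$, times the length of $f^n\gamma[0,t_0]$. By Yomdin's theorem \cite{Y}, the lengths of the iterates of a $C^\infty$ curve contained
in the compact invariant set $K$ grow at an exponential rate at most $\htop(f|_K)$. This gives one inequality, and shows that $\htop(f)>0$.

By Katok's theorem \cite{Kat}, \cite[Supplement]{KH}, $f$ has hyperbolic horseshoes with entropy arbitrarily close to $\htop(f)$. They lie in $A \subset \Int D$, and the lengths of the
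iterates of a small unstable arc of a horseshoe grow at a rate no less than its entropy. By Lemma~\ref{lem:length} and \eqref{eq:Bv}, these lengths are $O(v(z_n))$.
\end{proof}

\section{Almost symmetric arcs}\label{sec:symmetric}

We begin with the tent map. A {\em pair} consists of two affine maps $\varphi,\psi$ of slope $\pm1$ from a non-degenerate compact interval $W$ to $[-\omega,\omega]$. Its
{\em length} is $|W|$. We write $\psi = \epsilon\varphi + \Delta$ with $\epsilon = \pm1$, and call $\Delta$ the {\em offset}. If $T^k\varphi$ and $T^k\psi$ are both affine on an interval
$W' \subset W$, then after rescaling the parameter they form a pair of length $s^k|W'|$, a {\em descendant at time $k$}. For a descendant at time $1$, a direct computation gives
\begin{equation}\label{eq:offset}
\Delta' = 1 - \epsilon' \pm s\Delta .
\end{equation}
A pair is {\em free} if there are no $n \ge 0$ and no non-degenerate interval on which $T^n\varphi = T^n\psi$. Restrictions and descendants of free pairs are free.

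\begin{lem}\label{lem:merge}
Suppose that $\varphi \neq \psi$ and that no restriction of $(\varphi,\psi)$ is free. Then there is $j \ge 0$ such that $T^j\varphi$ and $T^j\psi$ are affine and $T^j\varphi = -T^j\psi$ on all
of $W$. The offset has the form $\sum_{i=1}^j e_is^{-i}$ with $e_i \in \{0,\pm2\}$.
\end{lem}

\begin{proof}
Every subinterval of $W$ contains an interval $W'$ on which, for some $n$, the maps $T^n\varphi$ and $T^n\psi$ are equal and affine. Let $j<n$ be the last time at which $T^j\varphi$ and
$T^j\psi$ are different maps on $W'$. Then $T^j\varphi = -T^j\psi$ on $W'$, so the descendant at time $j$ has $\epsilon_j = -1$ and $\Delta_j = 0$. By \eqref{eq:offset},
\[
\Delta = \sum_{i=1}^j \pm(1-\epsilon_i)s^{-i},
\]
and if $j \ge 1$ the coefficient of $s^{-j}$ is non-zero. Since $s$ is transcendental, $\Delta$ determines $j$. So $T^j\varphi = -T^j\psi$ on a dense set, hence on $W$. If one of these two maps had
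a turning point in $\Int W$, so would the other, and their values there would contradict \eqref{eq:ck}.
\end{proof}

\begin{lem}\label{lem:free}
There are $\eta,\eta'>0$ and a finite set $\cE \ni 0$ such that:
\begin{itemize}
\item[(i)] every pair of length at least $\eta$ with offset not in $\cE$ has a free restriction;
\item[(ii)] every free pair has, at arbitrarily large times, descendants of length $7\eta$ with $\dist(\Delta,\cE) > \eta'$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $m$ with $s^m \ge 6$, and let $7\eta$ be smaller than the distance between any two points of $\bigcup_{j<m}T^{-j}(0)$. For a pair of length $\ell \le 7\eta$, each of $T^m\varphi$ and $T^m\psi$ has
at most one turning point, so there is a descendant at time $m$ of length $s^m\ell/3 \ge 2\ell$. Hence every pair has, at some time, a descendant of length $7\eta$, and a pair of length $7\eta$ has one at time $m$.

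Choose $j_0$ with $s^{j_0}\eta > 2\omega$, and let $\cE$ be the set of sums $\sum_{i=1}^{j_0}e_is^{-i}$ with $e_i \in \{0,\pm2\}$. For a pair of length at least $\eta$, the time $j$ in
Lemma~\ref{lem:merge} is less than $j_0$. This proves (i).

By \eqref{eq:offset}, the offset of a descendant at time $m$ is $\Phi(\Delta)$, where $\Phi$ belongs to a finite family of maps $\Delta \mapsto \pm s^m\Delta + P(s)$ with $P$ an integer polynomial.
Choose $\eta'$ so that for all such $\Phi$ and all $e,e' \in \cE$, the number $|\Phi(e) - e'|$ is either $0$ or larger than $(s^m+1)\eta'$. Given a free pair, take a chain of descendants of length $7\eta$,
each a descendant of the previous one at time $m$, with offsets $\Delta_{l+1} = \Phi_l(\Delta_l)$. Suppose that from some index on, each $\Delta_l$ is within $\eta'$ of a point $e^l \in \cE$. Then
$e^{l+1} = \Phi_l(e^l)$, so $|\Delta_l - e^l|$ is multiplied by $s^m$ at each step, and therefore $\Delta_l = e^l$. After finitely many further steps, $e^l$ is a polynomial in $s$ with integer coefficients.
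It is also an integer combination of negative powers of $s$, so $e^l = 0$. But a pair with offset $0$ is not free. This proves (ii).
\end{proof}

We call a descendant at a time $k \ge 1$ {\em good} if it has length $2\eta$, is the middle part of a descendant of length larger than $4\eta$ at the same time, and has $\dist(\Delta,\cE) > \eta'$.
Its values are then less than $1-\eta$. Consider the compact family of pairs with $W = [0,\ell]$, $\eta \le \ell \le 3\eta$, and $\dist(\Delta,\cE) \ge \eta'$. By Lemma~\ref{lem:free} each of
them has two good descendants, on disjoint closed subintervals of $\Int W$, and this persists with the same times for nearby pairs. So there is $k_*$ such that the two times can always be taken to be
at most $k_*$. We fix $\alpha \in (0,1]$ with
\begin{equation}\label{eq:alpha}
L^{\alpha k_*} \le 3/2 .
\end{equation}

We now transfer this doubling to the H\'enon map, using $r = \lceil 1 + 8/\beta \rceil$. Let $\Lambda_0 - 1$ be a bound for the first $r$ derivatives of $\sqrt{(1-x)/a_*}$ on $[-\xi,\pi^{-1}(1-\eta)]$.
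Let $\sigma$ and $\tau$ be graphs, each traversed in one of the two directions, whose initial points have first coordinates $x$ and $x'$. Their offset is $\pi(x') - \epsilon\pi(x)$, where $\epsilon = 1$ if
the directions agree and $\epsilon = -1$ otherwise.

\begin{df}\label{df:window}
A {\em window} consists of two oriented $\Lambda_0$-graphs, over intervals whose $\pi$-images have lengths in $[\eta,3\eta]$, with offset at distance at least $\eta'$ from $\cE$.
\end{df}

\begin{pro}\label{pro:window}
There is $\eps_0>0$ such that, for $f$ close to $q$ and every gauge $d$, there are $\delta>0$ and $n_1$ with the following property. If $(\sigma,\tau)$ is a window and $n \ge n_1$, then $f^n\sigma$ and
$f^n\tau$ have no matching with error at most $\delta$ and $\cost_\alpha \le \eps_0B_n^\alpha$.
\end{pro}

\begin{proof}
We first prove the following claim, for small $\eps_0$, $f$ close to $q$, every gauge, and $n \ge n_* = n_*(f,d)$.

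{\em If $(\sigma,\tau)$ is a window and $f^n\sigma$, $f^n\tau$ have a matching with error at most $|b|c_d$ and $\cost_\alpha \le \eps_0B_n^\alpha$, then there are $k \in [1,k_*]$ and a window
$(\sigma',\tau')$ such that a restriction of this matching matches $f^{n-k}\sigma'$ and $f^{n-k}\tau'$ with at most half the $\alpha$-cost.}

If not, there are counterexamples $(\sigma_i,\tau_i,\theta_i)$ along a test sequence, with $\cost_\alpha = o(B_{n_i}^\alpha)$ and hence $\cost_1 = o(B_{n_i})$. We may assume that the oriented intervals under
$\sigma_i$ and $\tau_i$ converge. Parametrize each graph by the $\pi$-distance of its first coordinate from that of its initial point. By \eqref{eq:equi}, the $f_i^{n_i}$-image of a subcurve of parameter length
$\ell$ has variation $(w\ell + o(1))B_{n_i}$, uniformly. Since $w>0$, the parameter intervals without matched points, and those of the gaps, have lengths tending to $0$. By Lemmas~\ref{lem:compare} and
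\ref{lem:length}, applied to the whole curves and to initial pieces, the two graphs have the same parameter length in the limit and $\sup|\theta_i(t) - t| \to 0$.

The limit is thus a pair in our compact family. Take two good descendants of it, on disjoint closed intervals $W_1$ and $W_2$. Let $W'$ be one of them, and $k \le k_*$ its time. Cut out of $\sigma_i$ and $\tau_i$
subcurves with matched endpoints whose parameter intervals converge to $W'$. As functions of $x$, their $f_i^k$-images differ from $x \mapsto (q^k(x),q^{k-1}(x))$ by $o(1)$ in $C^r$, because $b_i \to 0$. On
the limit intervals $(q^k)' \neq 0$ and $q^k < \pi^{-1}(1-\eta)$. So these images are graphs of functions $C^r$-close to $\pm\sqrt{(1-x)/a_*}$, and for large $i$ they form a window. For large $i$ no gap meets both
the subcurves for $W_1$ and those for $W_2$, so one of the two restricted matchings has at most half the cost. This contradiction proves the claim.

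Now suppose that a window has a matching as in the proposition, with $\delta \le |b|c_d$. By \eqref{eq:alpha}, each application of the claim multiplies the ratio $\cost_\alpha/B_n^\alpha$ by at most $3/4$. So we can
repeat it until the time drops to some $m < n_*$, which takes at least $(n-n_*)/k_*$ steps. We end with a window $(\sigma,\tau)$ and a matching of $f^m\sigma$ and $f^m\tau$ with
\[
\cost_\alpha \le (3/4)^{(n-n_*)/k_*}\eps_0B_{n_*}^\alpha .
\]
If $n_1$ is large this is less than $1$, so there are no gaps, and the endpoints are matched. The maps $f^{-m}$, $0 \le m<n_*$, are uniformly continuous on $Q$. So if $\delta$ is small enough, the initial points of $\sigma$
and $\tau$ are so close to each other, and likewise their terminal points, that $\epsilon = 1$ and the offset has modulus less than $\eta'$. This is impossible for a window, since $0 \in \cE$.
\end{proof}

The next definition involves only the ordered ray and the restriction of the gauge to it.

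\begin{df}\label{df:center}
Let $N \in \N$ and $\delta>0$. A point $z \in \Gamma$ is an {\em $(N,\delta)$-center} if there are $z^- < z < z^+$ in $\Gamma$ with
\[
v(z^-) \le \tfrac35 v(z), \qquad v(z^+) \le 2v(z),
\]
such that the arcs from $z$ to $z^-$ and from $z$ to $z^+$ have a matching with error at most $\delta$ and $\cost_{1/N} \le v(z)^{1/N}/N$.
\end{df}

In this situation every gap has $V^+(G) \le v(z)$, so $\cost_{\alpha'} \le v(z)^{\alpha'}/N$ for all $\alpha' \in [1/N,1]$. In particular, an $(N,\delta)$-center is an $(N',\delta)$-center for all $N' \le N$.

\begin{pro}\label{pro:centers}
Given $\eps>0$, there is $N$ such that, for $f$ close to $q$ and every gauge, there is $\delta>0$ with the following property. If $z$ is an $(N,\delta)$-center and $v(z)$ is large enough, then
$|v(z)/v(z_m) - 1| < \eps$ for some $m$.
\end{pro}

\begin{proof}
Otherwise there are $f_i \to q$ and gauges $d_i$ such that for every $\delta>0$ there are $(i,\delta)$-centers arbitrarily far along the ray which violate the conclusion. Choose one of them, with $\delta$ smaller than
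$|b_i|c_{d_i}$ and than the constant $\delta$ of Proposition~\ref{pro:window} for $(f_i,d_i)$. Write it as $f_i^{n_i}\gamma_i(t^i)$ with $t_0 \le t^i < \mu_it_0$. We can arrange that $n_i - i$ exceeds both
$n_*(f_i,d_i)$ and the constant $n_1$ of Proposition~\ref{pro:window}. We have a test sequence, and may assume that $\chi(t^i) \to \zeta$. By Proposition~\ref{pro:ray} and the choice of the centers,
\[
\omega < \zeta < s\omega .
\]
Use $\chi(t)$ as the parameter of the point $f_i^{n_i}\gamma_i(t)$. By Proposition~\ref{pro:ray} we may assume that the parameters of the points $z^\pm$ converge to $\zeta^\pm$, with $\zeta^- \le \frac35\zeta$. The matchings
have $\cost_\alpha = o(B_{n_i}^\alpha)$. As in the proof of Proposition~\ref{pro:window}, Lemma~\ref{lem:compare} shows that $\zeta^+ - \zeta = \zeta - \zeta^-$, that the matched points become dense, and that the matchings
converge uniformly to the reflection $\zeta - t \mapsto \zeta + t$.

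Since $\frac75 < s$, the maps
\[
\varphi(t) = g(\zeta/s - t), \qquad \psi(t) = g(\zeta/s + t), \qquad 0 \le t \le \tfrac25\zeta/s,
\]
are affine and form a pair, with $\varphi \ne \psi$. Suppose that it has no free restriction, and let $j$ be as in Lemma~\ref{lem:merge}. Then $g(s^{j-1}\zeta) = 0$. As $\omega$ is the only zero of $g$ in $[0,s\omega]$, we have $j \ge 2$.
Moreover, $g$ is affine on $s^{j-1}[\frac35\zeta,\zeta]$ and on $s^{j-1}[\zeta,\frac75\zeta]$. But $g$ has turning points at $s^{j-1}\omega$ and $s^j\omega$. So $\omega \le \frac35\zeta$ and $\frac75\zeta \le s\omega$,
which gives $s \ge \frac73$, a contradiction.

So the pair has a free restriction, and by Lemma~\ref{lem:free} it has a good descendant at a time $k+1$, with $k$ so large that $\frac35 s^k\zeta > \chi(t_1)$. Take subarcs of $\gamma_i$ whose parameter intervals converge to the two
intervals corresponding to this descendant, and whose endpoints are matched after $n_i$ iterates. Their $f_i^k$-images lie in $D$ and converge in $C^r$ to arcs of $t \mapsto (X(\mu^kt),X(\mu^{k-1}t))$ on which the first coordinate has
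non-zero derivative. As before, they form a window for large $i$. The $f_i^{n_i-k}$-images of this window are matched with $\cost_\alpha = o(B_{n_i-k}^\alpha)$, contrary to Proposition~\ref{pro:window}.
\end{proof}

\begin{pro}\label{pro:salient}
Let $N \in \N$. If $C_0$ is large enough and $f$ is close to $q$, both depending on $N$, then for every gauge, every $\delta>0$, and all sufficiently large $n$, the salient point $z_n$ is an $(N,\delta)$-center and
\[
|v(z_{n+1})/v(z_n) - s| < 1/N .
\]
\end{pro}

\begin{proof}
The conclusion does not involve $r$, and here we use Sections~\ref{sec:matchings} and \ref{sec:variation} with $r = \lceil 1 + 8N/\beta \rceil$. Define $t^\pm$ by $\chi(t^\pm) = (1 \pm 0.41)\omega$, and put
$z^\pm = f^n\gamma(t^\pm)$. By Proposition~\ref{pro:ray}, for $f$ close to $q$ and $n \ge n_*(f,d)$ we have the stated bound on $v(z_{n+1})/v(z_n)$, as well as $v(z^-) \le \frac35v(z_n)$ and $v(z^+) \le 2v(z_n)$.

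Since $1.41 < s$, we have $X'>0$ and $|X|<1$ on $[t^-,t^+]$, and $X(t^-) = -X(t^+)$. On this interval $f\gamma$ is $C^r$-close to $t \mapsto (q(X(t)),X(t))$, and lies in $D$. Fix a small $\rho>0$. For $f$ close to $q$, each of the arcs
$f\gamma[t^-,t_0]$ and $f\gamma[t_0,t^+]$ consists of a $\Lambda$-graph over $[q(X(t^+)) + \rho,\, 1-\rho]$, with $\Lambda$ depending on $\rho$, and two end pieces with $\|\cdot\| \le C\sqrt\rho$. Match the $f^{n-1}$-images of the two graphs by
Proposition~\ref{pro:matching}, with exponent $1/N$ and $\eps = \rho$, and add the images of the four end pieces as gaps. By \eqref{eq:small} and \eqref{eq:Bv}, for large $n$,
\[
\cost_{1/N} \le C\big(\rho + \rho^{\beta/(2N)}\big)\, v(z_n)^{1/N},
\]
where $C$ does not depend on $\rho$. For small $\rho$ this is the required bound. Matched points are at Euclidean distance at most $L^{1-n}$, so the error tends to $0$ as $n \to \infty$.
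\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:index}}\label{sec:proofs}

For each $a_* \in \cA$ choose $\eps = \eps(a_*) \in (0,\frac1{100})$ such that
\begin{equation}\label{eq:eps}
\frac{1-\eps}{1+\eps}\,(s-\eps)^2 > 2+\eps .
\end{equation}
Let $N = N(a_*) \ge 1/\eps$ be as in Proposition~\ref{pro:centers}. Take $C_0 = C_0(a_*)$ large enough for the two values of $r$ used in Section~\ref{sec:symmetric}. Let $U(a_*)$ be an open neighborhood of $(a_*,0)$ in which
Lemmas~\ref{lem:ray} and \ref{lem:entropy} and Propositions~\ref{pro:centers} and \ref{pro:salient} hold with these constants. Let $Z_m$ be the image under $f^m \circ \gamma$ of $\chi^{-1}([(1-3\eps)\omega,(1+3\eps)\omega])$. By
Proposition~\ref{pro:ray} we can shrink $U(a_*)$ so that the arcs $Z_m$ are pairwise disjoint and, for every gauge and all large $m$,
\begin{equation}\label{eq:Z}
|v(z)/v(z_m) - 1| < \eps \quad \text{implies} \quad z \in Z_m .
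\end{equation}
We set $\cU = \bigcup_{a_* \in \cA} U(a_*)$.

\begin{proofof}{Theorem~\ref{thm:main}}
Let $f$ and $f'$ have parameters in $U(a_*)$ and $U(a_*')$, and mark all objects belonging to $f'$ by a prime. Interchanging the two maps if necessary, we can assume that $N \ge N'$. Let $h : K \to K'$ be a homeomorphism.
By Lemma~\ref{lem:ray} it maps $\Gamma$ onto $\Gamma'$, preserving the order.

Extend $h$ and $h^{-1}$ to continuous maps $F, F' : Q \to \R^2$ by Tietze's theorem, and put
\[
d(z,\tilde z) = C_2\big(|z-\tilde z| + |F(z)-F(\tilde z)|\big), \qquad d'(z,\tilde z) = C_2\big(|z-\tilde z| + |F'(z)-F'(\tilde z)|\big),
\]
where $C_2 = \max\{C_0,C_0'\}$. These are gauges, and $h : (K,d) \to (K',d')$ is an isometry. So $v'(h(z)) = v(z)$, and $h$ maps $(N,\delta)$-centers to $(N,\delta)$-centers, which are $(N',\delta)$-centers.

Take $\delta$ from Proposition~\ref{pro:centers} for $(f',d')$. By Proposition~\ref{pro:salient}, $z_n$ is an $(N,\delta)$-center for all large $n$. Hence there are integers $m(n) \to \infty$ with
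\begin{equation}\label{eq:near}
|v(z_n)/v'(z'_{m(n)}) - 1| < \eps' .
\end{equation}
As $1/N \le 1/N' \le \eps'$, Proposition~\ref{pro:salient} also gives, for large $n$ and $m$,
\[
\sqrt2 - \eps' < \frac{v(z_{n+1})}{v(z_n)} < 2 + \eps', \qquad \frac{v'(z'_{m+1})}{v'(z'_m)} > s' - \eps' .
\]
If $m(n+1) \le m(n)$, then $v(z_{n+1})/v(z_n) \le (1+\eps')/(1-\eps') < \sqrt2 - \eps'$. If $m(n+1) \ge m(n) + 2$, then $v(z_{n+1})/v(z_n) > 2+\eps'$ by \eqref{eq:eps}. Both are impossible, so there is $R \in \Z$ with
$m(n) = n + R$ for all large $n$. By \eqref{eq:near} and Lemma~\ref{lem:entropy},
\[
\htop(f) = \limsup_{n \to \infty} \frac1n \log v(z_n) = \limsup_{n \to \infty} \frac1n \log v'(z'_{n+R}) = \htop(f') .
\]
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:index}}
Apply the previous proof with $f' = f$ and $a_*' = a_*$, and any two gauges for which $h$ is an isometry. It gives an integer $R$, and $h(z_n) \in Z_{n+R}$ for all large $n$ by \eqref{eq:near} and \eqref{eq:Z}. The arcs $Z_m \ni z_m$ are
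disjoint and do not depend on the gauges. So $R = R(h)$ depends only on $h$, the point $h(z_n)$ lies between $z_{n+R-1}$ and $z_{n+R+1}$, and $R(f) = 1$.

Given homeomorphisms $h_1$ and $h_2$, consider on $K$ the metric
\[
d_0(z,\tilde z) = C_0\big(|z-\tilde z| + |h_1z - h_1\tilde z| + |h_2h_1z - h_2h_1\tilde z|\big),
\]
and its images $d_1$ under $h_1$ and $d_2$ under $h_2h_1$. By Tietze's theorem all three extend to gauges; let $v_0, v_1, v_2$ be the corresponding functions on $\Gamma$. For large $n$, each of the ratios
\[
\frac{v_0(z_n)}{v_1(z_{n+R(h_1)})}, \qquad \frac{v_1(z_{n+R(h_1)})}{v_2(z_{n+R(h_1)+R(h_2)})}, \qquad \frac{v_0(z_n)}{v_2(z_{n+R(h_2h_1)})}
\]
is within $\eps < \frac1{100}$ of $1$, by \eqref{eq:near}. Since $v_2(z_{m+1})/v_2(z_m) > 1.4$ for large $m$, we get $R(h_2h_1) = R(h_1) + R(h_2)$. The last assertion of the theorem follows from $R(f) = 1$.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:many}}
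The function $a \mapsto \htop(q_a)$ is continuous \cite{MT}, so it takes uncountably many values on $\cA$. The open set $\{a : (a,0) \in \cU\}$ has countably many components, so one of them contains points $a_1 < a_2$ of $\cA$ with different
entropies. For small $b_0$ the rectangle $[a_1,a_2] \times [-b_0,b_0]$ lies in $\cU$. By Lemma~\ref{lem:entropy} and Proposition~\ref{pro:salient}, $\htop(H_{a_j,b}) \to \htop(q_{a_j})$ as $b \to 0$. So we can assume that
$\htop(H_{a_1,b}) \neq \htop(H_{a_2,b})$ for $0<|b| \le b_0$. For fixed $b \neq 0$ the entropy depends continuously on $a$ \cite{Kat, N, Y}, and hence takes all values in an interval. Now apply Theorem~\ref{thm:main}.
\end{proofof}

\end{document}
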